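# On distribution-free inference for regressions with many weakly exogenous regressors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a linear regression with $T$ observations and $d$ regressors which may depend on the past errors in an unknown way. Least squares inference is in general justified only for $d^2=o(T)$. Using the feedback form of a linear transformation from goodness-of-fit testing, we construct an efficient estimator and an asymptotically distribution-free test for $d\log d=o(T)$. We then show that the logarithm is necessary. If $d\log T/T\to\infty$, no estimator converges at any polynomial rate, even when the errors are Gaussian and the design is well conditioned on every window of length of order $d$.

## 1. Introduction

Let $(x_t,y_t)$, $1\le t\le T$, be observations from the model
$$
y_t=x_t^*\vartheta+\varepsilon_t,\qquad \mathbf E(\varepsilon_t\mid\mathcal F_{t-1})=0, \tag{1.1}
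$$
where $\vartheta\in\mathbb R^d$ is unknown, $*$ denotes transposition, and the regressor $x_t$ is $\mathcal F_{t-1}$-measurable. This assumption is called *weak exogeneity*. It allows *feedback* from the errors to later regressors, as in autoregressions and controlled systems. The mechanism of the feedback is unknown.

For a given vector $c\ne0$ we want to estimate $\psi=c^*\vartheta$ and to test
$$
\mathscr H_0:\ \psi=\psi_0 .
$$
The test should be *asymptotically distribution-free* (ADF): the null limit of its statistic must not depend on $\vartheta$, on the errors or on the feedback. The dimension $d$ grows with $T$, and no sparsity is assumed. The question is how fast $d$ may grow.

Two cases are well understood. If the regressors are independent of the errors, the least squares estimator $\hat\vartheta$ is unbiased, and inference is possible with $d$ proportional to $T$ (Cattaneo, Jansson and Newey [4]). If $d$ is fixed and $T^{-1}\sum x_tx_t^*\to\Sigma$, feedback does no harm:
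$$
c^*\hat\vartheta-\psi=\frac1T\sum_{t=1}^Tc^*\Sigma^{-1}x_t\,\varepsilon_t+o_{\mathbf P}(T^{-1/2}), \tag{1.2}
$$
and the usual $t$-test is ADF (Lai and Wei [13]).

The combination of feedback and large $d$ is different. The bias of least squares in vector autoregressions grows with the dimension (Abadir, Hadri and Tzavalis [1]). Mikusheva and Sølvsten [18] showed that in (1.1) the bias can be of order $d/T$, so that (1.2) can fail once $d$ reaches $\sqrt T$. They corrected it, for $d$ up to the order of $T$, under a model of the feedback: the regressor is a strictly exogenous term plus a linear function of finitely many past errors.

Without such a model, the closest method is the decorrelation of Deshpande, Mackey, Syrgkanis and Taddy [8], developed further by Khamaru et al. [10]. It builds predictable weights recursively from the part of $c$ that is still unmatched, and it pays a logarithmic factor in the variance. Deshpande, Javanmard and Mehrabi [7] treat large $d$ under sparsity. On the negative side, Lattimore [14] and Lin et al. [17] showed that arbitrary adaptivity can inflate the error of one coordinate by a factor $\sqrt d$. The corrections of [5, 16], which pass the barrier $d\asymp\sqrt T$, are for independent observations.

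To our knowledge, it has remained open whether (1.2) can be recovered beyond this barrier under unrestricted feedback, and where the true limit lies. We answer both questions for designs whose Gram matrix is stable over time.

* If the sample splits into $L\gg\log d$ blocks with nearly equal Gram matrices, an explicit estimator satisfies (1.2) and gives an efficient ADF test (Theorems 1 and 2). For stable linear and nonlinear dynamics this requires only $d\log d=o(T)$.
* For $d\gtrsim\sqrt T$, the minimax error is $T^{-1/2}\bigl(1+\sqrt d\,e^{-\Theta(L)}\bigr)$ (Theorem 3 and Corollary 1). With blocks of length of order $d$, the threshold for the rate $T^{-1/2}$ is therefore $d\asymp T/\log T$. If $d$ is proportional to $T$, no consistent estimator exists.

The construction comes from goodness-of-fit testing. For diffusions with small noise, Kutoyants [12] reduces the natural statistic to the process
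$$
U(t)=W_t-\Bigl\langle\int_0^1h\,dW,\int_0^th\,ds\Bigr\rangle,\qquad \int_0^1hh^*\,ds=I,
$$
and turns it into a Wiener process $w$ by the transformation of Khmaladze [11]:
$$
w(t)=U(t)+\int_0^th^*N^{-1}k\,ds,\qquad k(t)=\int_0^th\,dU,\qquad N(t)=\int_t^1hh^*\,ds .
$$
Discrete relatives of this transformation are recursive residuals [3] and forward orthogonal deviations [2]. For independent data it has been used with $d=o(T^{1/3}/\log^2T)$ by Tan, Guo and Zhu [19].

Let us read the transformation as an equation for $k$:
$$
dk=h\,dw-hh^*N^{-1}k\,dt .
$$
It is a control law which steers $k$ to zero at time $1$. Its gain is the inverse of the information still to come. The same law without noise is
$$
r'=-hh^*N^{-1}r,\qquad r(0)=c. \tag{1.3}
$$
Its solution is $r(t)=N(t)c$, and the control $h^*N^{-1}r=h^*c$ is exactly the least squares weight function.

In model (1.1) the information still to come depends on future errors. We replace it in (1.3) by a forecast made on a short learning interval, a device also proposed in [12] against anticipating integrands. The weights become predictable, and the control law corrects the forecast errors as they appear. The decreasing horizon gives efficiency. A short final phase makes the remainder $r$ exponentially small.

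## 2. Auxiliary results

Split the sample into $L\ge2$ consecutive blocks $I_0,\dots,I_{L-1}$ of length $m$. We assume $T=Lm$; otherwise the last observations are discarded. Put
$$
S_b=\sum_{t\in I_b}x_tx_t^*,\qquad S=\sum_bS_b,\qquad \xi=\sum_{t=1}^Tx_t\varepsilon_t .
$$
For a non-random positive definite matrix $\Sigma$ and $0<\delta\le1/7$, introduce the event
$$
\Omega=\bigl\{(1-\delta)m\Sigma\preceq S_b\preceq(1+\delta)m\Sigma,\quad b=0,\dots,L-1\bigr\}. \tag{2.1}
$$
The statistician knows neither $\Sigma$ nor $\delta$. Denote
$$
\rho=\frac{2\delta}{1-\delta}\le\frac13,\qquad v=\frac{c^*\Sigma^{-1}c}{T},\qquad \bar w_t=\frac{x_t^*\Sigma^{-1}c}{T}.
$$
Thus $\bar w_t$ are the weights in (1.2). In this section and in Theorem 1, $C$ denotes absolute constants.

$\mathcal C1$. *The relations (1.1) hold, $x_t$ is $\mathcal F_{t-1}$-measurable, and $\mathbf E(\varepsilon_t^2\mid\mathcal F_{t-1})\le\sigma^2$.*

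Fix an integer $\ell$ with $0\le\ell\le L/2-1$, the length of the final phase, and put $n=L-1-\ell\ge L/2$. The forecast of the remaining information is
$$
N_b=n_bS_0,\qquad n_b=\max(n+1-b,\,1),\qquad b=1,\dots,L-1 .
$$
The discrete version of (1.3) is
$$
r_1=c,\qquad w_t=x_t^*N_b^{-1}r_b\quad(t\in I_b),\qquad r_{b+1}=r_b-S_bN_b^{-1}r_b, \tag{2.2}
$$
with $w_t=0$ on $I_0$. Singular matrices, which do not occur on $\Omega$, are inverted in the Moore–Penrose sense. The weight $w_t$ is $\mathcal F_{t-1}$-measurable, and
$$
\sum_{t=1}^Tw_tx_t=c-r_L. \tag{2.3}
$$

The first lemma is deterministic.

**Lemma 1.** *On the event $\Omega$,*
$$
\sum_{t=1}^T(w_t-\bar w_t)^2\le Cv\Bigl(\delta^2+\frac{\ell+1}{L}\Bigr),\qquad r_L^*\Sigma^{-1}r_L\le C\rho^{2\ell+2}\,c^*\Sigma^{-1}c .
$$

*Proof.* Multiplying $x_t$ and $c$ by $\Sigma^{-1/2}$ multiplies $r_b$ by $\Sigma^{-1/2}$ and does not change $w_t$ or $\bar w_t$. So we may take $\Sigma=I$ and $v=|c|^2/T$. Put
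$$
A_b=S_0^{-1/2}S_bS_0^{-1/2},\qquad p_b=n_b^{-1}S_0^{-1/2}r_b,
$$
with $n_L=1$. On $\Omega$ we have $\|A_b-I\|\le\rho$. Moreover, $w_t=x_t^*S_0^{-1/2}p_b$ for $t\in I_b$, and for every vector $p$
$$
\sum_{t\in I_b}\bigl(x_t^*S_0^{-1/2}p\bigr)^2=p^*A_bp\le\tfrac43|p|^2. \tag{2.4}
$$
The recursion (2.2) becomes
$$
p_{b+1}=p_b+\frac{(I-A_b)p_b}{n_b-1}\quad(b<n),\qquad p_{b+1}=(I-A_b)p_b\quad(b\ge n).
$$

For $b<n$, one step multiplies the quantity $|p_b-p_1|+|p_1|$ by at most $1+\rho/(n_b-1)$. Since $\sum_{k=j}^{n-1}1/k\le\log(en/j)$, we obtain
$$
|p_b-p_1|\le|p_1|\bigl[(en/n_b)^{\rho}-1\bigr],\qquad 1\le b\le n .
$$
For $0<s\le1$ we have $(e/s)^\rho-1\le\rho\,(e/s)^{1/3}\log(e/s)$. The right-hand side is decreasing and square integrable on $(0,1)$. Comparing the sum with the integral gives
$$
\sum_{b=1}^n|p_b-p_1|^2\le C\rho^2n|p_1|^2. \tag{2.5}
$$
In the final phase,
$$
|p_{n+i}|\le\rho^i(en)^{1/3}|p_1|,\qquad 0\le i\le\ell+1. \tag{2.6}
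$$
Also,
$$
n|p_1|^2=\frac{c^*S_0^{-1}c}{n}\le\frac{|c|^2}{(1-\delta)mn}\le Cv .
$$

Let $w_t^\circ=x_t^*S_0^{-1}c/n$ on $I_1\cup\dots\cup I_n$, and let $w_t^\circ=0$ elsewhere. By (2.4)–(2.6),
$$
\sum_t(w_t-w_t^\circ)^2\le C\rho^2v\le C\delta^2v .
$$
On $\Omega$ we have $\|(T/n)S_0^{-1}-I\|\le C\bigl(\delta+(\ell+1)/L\bigr)$. Hence the blocks $I_1,\dots,I_n$ contribute at most $Cv\bigl(\delta+(\ell+1)/L\bigr)^2$ to $\sum_t(w_t^\circ-\bar w_t)^2$. Each of the other $\ell+1$ blocks contributes at most $(1+\delta)v/L$. This proves the first bound.

Finally, (2.6) with $i=\ell+1$ gives
$$
|r_L|^2\le(1+\delta)m|p_L|^2\le C\rho^{2\ell+2}n^{2/3}m|p_1|^2\le C\rho^{2\ell+2}|c|^2 . \qquad\square
$$

The event $\Omega$ depends on the whole sample. The next lemma shows that this causes no difficulty.

**Lemma 2.** *Assume $\mathcal C1$. Let $f_t$ be $\mathcal F_{t-1}$-measurable vectors such that $\sum_t|f_t|^2\le D$ on $\Omega$, where $D$ is non-random. Then*
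$$
\mathbf E\Bigl[\Bigl|\sum_tf_t\varepsilon_t\Bigr|^2\mathbb 1_\Omega\Bigr]\le\sigma^2D .
$$

*Proof.* The vectors $\tilde f_t=f_t\,\mathbb 1\{\sum_{s\le t}|f_s|^2\le D\}$ are predictable, coincide with $f_t$ on $\Omega$, and always satisfy $\sum_t|\tilde f_t|^2\le D$. The martingale differences $\tilde f_t\varepsilon_t$ are orthogonal, so $\mathbf E|\sum_t\tilde f_t\varepsilon_t|^2\le\sigma^2D$. $\square$

Taking $f_t=\Sigma^{-1/2}x_t$, we obtain
$$
\mathbf E\bigl[\xi^*\Sigma^{-1}\xi\;\mathbb 1_\Omega\bigr]\le(1+\delta)\sigma^2dT. \tag{2.7}
$$

## 3. Main results

### 3.1. Estimator and test

With $\hat\vartheta=S^{-1}\sum_tx_ty_t$, define
$$
\hat\psi=\sum_{t=1}^Tw_ty_t+r_L^*\hat\vartheta. \tag{3.1}
$$
The first theorem is a finite-sample version of (1.2). It allows conditional heteroskedasticity.

**Theorem 1.** *Under condition $\mathcal C1$,*
$$
\mathbf E\Bigl[\Bigl(\hat\psi-\psi-\sum_{t=1}^T\bar w_t\varepsilon_t\Bigr)^2\mathbb 1_\Omega\Bigr]\le C\sigma^2v\Bigl(\delta^2+\frac{\ell+1}{L}+d\,\rho^{2\ell+2}\Bigr).
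$$

*Proof.* By (2.3), on $\Omega$,
$$
\hat\psi-\psi-\sum_t\bar w_t\varepsilon_t=\sum_t(w_t-\bar w_t)\varepsilon_t+r_L^*S^{-1}\xi .
$$
The first term is bounded by Lemmas 1 and 2. On $\Omega$ we have $S\succeq(1-\delta)T\Sigma$, so the Cauchy–Schwarz inequality gives
$$
(r_L^*S^{-1}\xi)^2\le\frac{(r_L^*\Sigma^{-1}r_L)\,(\xi^*\Sigma^{-1}\xi)}{(1-\delta)^2T^2}.
$$
By Lemma 1 and (2.7), its expectation over $\Omega$ is at most $C\sigma^2v\,d\rho^{2\ell+2}$. $\square$

Now consider an arbitrary sequence of models with $T\to\infty$. All quantities may depend on $T$.

$\mathcal C2$. *We have $L/\log(ed)\to\infty$, and $\mathbf P(\Omega)\to1$ for some $\Sigma$ and some $\delta\to0$.*

$\mathcal C3$. *We have $\mathbf E(\varepsilon_t^2\mid\mathcal F_{t-1})=\sigma^2>0$ and $\mathbf E(\varepsilon_t^4\mid\mathcal F_{t-1})\le\kappa\sigma^4$, with $\kappa$ fixed.*

Choose $\ell=\lceil\log d\rceil$ and put
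$$
\hat\sigma^2=\frac1T\sum_t(y_t-x_t^*\hat\vartheta)^2,\qquad Z_T=\frac{\hat\psi-\psi_0}{\hat\sigma\,(c^*S^{-1}c)^{1/2}} .
$$
Let $z_{\alpha/2}$ be the upper $\alpha/2$ quantile of $\mathcal N(0,1)$.

**Theorem 2.** *Under conditions $\mathcal C1$ and $\mathcal C2$,*
$$
\hat\psi-\psi=\sum_t\bar w_t\varepsilon_t+o_{\mathbf P}(\sigma\sqrt v). \tag{3.2}
$$
*If $\mathcal C3$ also holds and $(\psi-\psi_0)/(\sigma\sqrt v)\to\gamma$, then $Z_T\Longrightarrow\mathcal N(\gamma,1)$. In particular, the test $\mathbb 1\{|Z_T|>z_{\alpha/2}\}$ is ADF and has asymptotic size $\alpha$.*

*Proof.* By $\mathcal C2$, the choice of $\ell$ is admissible for large $T$, and $(\ell+1)/L\to0$. Also $d\rho^{2\ell+2}\le\rho^2d\,9^{-\log d}\le\rho^2\to0$. So (3.2) follows from Theorem 1.

On $\Omega$,
$$
\Bigl|\frac1v\sum_t\bar w_t^2-1\Bigr|\le\delta,\qquad \max_t\frac{\bar w_t^2}{v}\le\frac{1+\delta}{L},
$$
the second inequality because one term is at most the sum over its block. Truncate $\bar w_t$ as in Lemma 2, with $D=2v$. By $\mathcal C3$, the conditional variances of $\bar w_t\varepsilon_t/(\sigma\sqrt v)$ then sum to $1+o_{\mathbf P}(1)$, and the conditional fourth moments sum to $o_{\mathbf P}(1)$. The martingale central limit theorem [9, Corollary 3.1] gives
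$$
\frac1{\sigma\sqrt v}\sum_t\bar w_t\varepsilon_t\Longrightarrow\mathcal N(0,1).
$$

It remains to consider the denominator of $Z_T$. On $\Omega$ we have $c^*S^{-1}c/v\to1$ and
$$
\hat\sigma^2=\frac1T\sum_t\varepsilon_t^2-\frac1T\,\xi^*S^{-1}\xi .
$$
The first term is $\sigma^2(1+o_{\mathbf P}(1))$ by $\mathcal C3$. The second is $O_{\mathbf P}(\sigma^2d/T)$ by (2.7). Since $S_0$ is invertible on $\Omega$, we have $d\le m$, and hence $d/T\le1/L\to0$. $\square$

For Gaussian errors and non-random regressors, $\sigma^2v(1+o(1))$ is the Cramér–Rao bound. In this sense $\hat\psi$ is efficient, and feedback costs nothing to first order.

The estimator is linear in $c$, so Theorem 2 also gives the joint normality of any fixed number of contrasts. Adding $q$ regressors to the model and testing their coefficients yields an ADF specification test with limit $\chi^2_q$, provided the enlarged design satisfies $\mathcal C2$.

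### 3.2. Lower bound

The term $d\rho^{2\ell+2}$ in Theorem 1 asks for about $\log d$ blocks. We show that no estimator can avoid this requirement. Here $\psi=\vartheta_1$ and $\Sigma=I$.

Call a model (1.1) *Gaussian* if $|\vartheta|\le1$ and, given $\mathcal F_{t-1}$, the error $\varepsilon_t$ has law $\mathcal N(0,\sigma^2)$ for some constant $\sigma^2\in[1,2]$. Let $\Omega'\subset\Omega$ be the event that the Gram matrix of *every* $m$ consecutive regressors lies between $(1-\delta)mI$ and $(1+\delta)mI$.

**Theorem 3.** *Let $0<\delta\le1/7$ and*
$$
216\,d/\delta\le m\le T\le d^2/1200 .
$$
*For every estimator $\tilde\psi$, possibly randomized, there is a Gaussian model such that $\mathbf P(\Omega')\ge1-e^{-d/2000}$ and*
$$
\mathbf P\Bigl\{|\tilde\psi-\vartheta_1|\ge0.4\sqrt{\frac{\delta d}{m}}\,\exp\Bigl(-\frac{648\,T}{\delta m}\Bigr)\Bigr\}\ge\frac15 .
$$

The idea is to draw $\vartheta$ at random and to keep the regressors orthogonal to its posterior mean. The responses then look like pure noise. For the design to be well conditioned, the posterior mean must keep turning. Since it is a martingale, it then grows geometrically, and this explains the exponential factor.

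*Proof.* The assumptions imply $d\ge259200/\delta$. Put
$$
J=\Bigl\lceil\frac T{d-1}\Bigr\rceil,\qquad \eta=\frac{216\,d}{\delta m}\le1,\qquad h=\frac{\delta\eta}{16}(1+\eta)^{-J},\qquad \Delta=\frac h{\sqrt\eta}.
$$
Note that $J\le3T/d\le d/400$. Define
$$
\tau_0=\frac hd,\qquad \tau_j=\tau_{j-1}-\frac{h^2}{d}(1+\eta)^j,\qquad 1\le j\le J .
$$
We have $\tau_0-\tau_J\le2h^2(1+\eta)^J/(d\eta)=\delta\tau_0/8$. Therefore the numbers $a_j^2=h/\tau_{j-1}$ satisfy
$$
d\le a_j^2\le\frac d{1-\delta/8}. \tag{3.3}
$$
Since $\tau_{j-1}-\tau_j>h\tau_{j-1}$, we also have
$$
\pi_j:=\frac1{\tau_j}-\frac{1+h}{\tau_{j-1}}>0 .
$$

*Step 1: the experiment.* Draw $\vartheta\sim\mathcal N(\mu_0,\tau_0I)$ with $\mu_0=\Delta e_1$. The data are produced in $J$ rounds of $d-1$ observations, and only the first $T$ observations are kept.

Suppose that, given everything generated in the rounds before round $j$, the law of $\vartheta$ is $\mathcal N(\mu_{j-1},\tau_{j-1}I)$. Put $u_{j-1}=\mu_{j-1}/|\mu_{j-1}|$, and choose by a fixed measurable rule an orthonormal basis $q_1,\dots,q_{d-1}$ of $u_{j-1}^\perp$. The regressors of round $j$ are
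$$
a_jq_1,\ \dots,\ a_jq_{d-1},
$$
and the responses follow (1.1) with independent $\mathcal N(0,1)$ errors. At the end of the round we generate two auxiliary variables, which the statistician does not see:
$$
a_ju_{j-1}^*\vartheta+\zeta_j,\qquad \vartheta+\pi_j^{-1/2}\zeta_j' .
$$
Here $\zeta_j\sim\mathcal N(0,1)$ and $\zeta_j'\sim\mathcal N(0,I)$ are independent of everything else.

After the round, the posterior precision is $(\tau_{j-1}^{-1}+a_j^2+\pi_j)I=\tau_j^{-1}I$. So the posterior law is $\mathcal N(\mu_j,\tau_jI)$ for some $\mu_j$. Given the earlier rounds, $\mu_j-\mu_{j-1}$ has law $\mathcal N(0,(\tau_{j-1}-\tau_j)I)$. In particular, $\mu_j\ne0$ almost surely, and the construction can continue.

For each fixed $\vartheta$, this defines a model $\mathbf P_\vartheta$ of the form (1.1) with $\sigma^2=1$. Indeed, every regressor is a function of earlier errors and of auxiliary noise independent of all the errors.

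*Step 2: the mixture is itself a model.* Let $\mathbf Q$ be the law of the experiment with $\vartheta$ integrated out. Let $\mathcal F_t$ be generated by $y_1,\dots,y_t$ and by the auxiliary variables of the rounds completed by time $t$. Then $x_t$ is $\mathcal F_{t-1}$-measurable.

The vectors $q_i$ are orthonormal and orthogonal to $\mu_{j-1}$. Hence, under $\mathbf Q$ and given the earlier rounds, the responses of round $j$ are independent Gaussian variables with mean $0$ and variance
$$
1+a_j^2\tau_{j-1}=1+h .
$$
Thus $\mathbf Q$ is a Gaussian model with parameter $0$ and $\sigma^2=1+h$.

*Step 3: the design is well conditioned.* By Step 1, under $\mathbf Q$,
$$
\mu_j=\Delta\Bigl(e_1+\sqrt\eta\sum_{i=1}^j(1+\eta)^{i/2}g_i\Bigr),
$$
where the $g_i$ are independent $\mathcal N(0,I/d)$ vectors. Let $G$ be the matrix with columns $e_1,g_1,\dots,g_J$.

The singular values of a $d\times J$ standard Gaussian matrix lie within $\sqrt J+s$ of $\sqrt d$ with probability at least $1-2e^{-s^2/2}$ [6, Theorem II.13]. The norm of its first row is at most $\sqrt J+s$ with probability at least $1-e^{-s^2/2}$. Take $s=\sqrt d/20$ and recall that $\sqrt J\le\sqrt d/20$. It follows that, with probability at least $1-3e^{-d/800}$,
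$$
\|G^*G-I\|\le0.21+0.1\le\tfrac12. \tag{3.4}
$$

Write $\mu_j=\Delta(1+\eta)^{j/2}G\lambda_j$. The vector $\lambda_j\in\mathbb R^{J+1}$ has coordinates
$$
\lambda_{0j}=(1+\eta)^{-j/2},\qquad \lambda_{ij}=\sqrt\eta\,(1+\eta)^{(i-j)/2}\,\mathbb 1\{i\le j\},\quad i\ge1 .
$$
Summing the geometric series gives $|\lambda_j|\ge1$.

Let $\Lambda$ be the matrix with columns $\lambda_0,\dots,\lambda_J$. Its row $0$ has norm at most $\sqrt{2/\eta}$. In the remaining part, every row sum and every column sum is at most
$$
\frac{\sqrt\eta}{1-(1+\eta)^{-1/2}}\le\frac4{\sqrt\eta}.
$$
Hence $\|\Lambda\|\le6/\sqrt\eta$. Under (3.4) we have $|G\lambda_j|^2\ge1/2$, and therefore
$$
\Bigl\|\sum_{j=0}^{J-1}u_ju_j^*\Bigr\|\le2\|G\|^2\|\Lambda\|^2\le\frac{108}\eta=\frac{\delta m}{2d}. \tag{3.5}
$$

The Gram matrix of round $j$ equals $a_j^2(I-u_{j-1}u_{j-1}^*)$. A window of $m$ consecutive observations contains at least $m/d-2$ complete rounds and meets at most $m/(d-1)+2$ rounds. By (3.3) and (3.5), the eigenvalues of its Gram matrix lie between
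$$
m-2d-\frac{\delta m}2\qquad\text{and}\qquad\frac{d}{1-\delta/8}\Bigl(\frac m{d-1}+2\Bigr).
$$
Since $2d\le\delta m/108$ and $1/(d-1)\le\delta/8$, both numbers belong to $[(1-\delta)m,(1+\delta)m]$. Thus
$$
\mathbf Q(\Omega')\ge1-3e^{-d/800}\ge1-e^{-d/2000}.
$$

*Step 4: conclusion.* Call $\vartheta$ *good* if $|\vartheta|\le1$ and $\mathbf P_\vartheta(\Omega')\ge1-e^{-d/2000}$. Under the prior, $\mathbf E|\vartheta|^2=\Delta^2+h\le0.01$. By Markov's inequality, the prior probability that $\vartheta$ is not good is at most
$$
0.01+3e^{-d/800+d/2000}\le\tfrac1{10}.
$$

Let $E=\{\tilde\psi<\Delta/2\}$. If $\mathbf Q(E)\le4/5$, then in the model $\mathbf Q$ the error is at least $\Delta/2$ with probability at least $1/5$.

Otherwise, since the prior probability of $\{\vartheta_1\ge\Delta\}$ is $1/2$, the event
$$
E\cap\{\vartheta_1\ge\Delta\}\cap\{\vartheta\text{ is good}\}
$$
has probability greater than $4/5-1/2-1/10=1/5$ in the joint experiment. So there is a good $\vartheta$ with $\vartheta_1\ge\Delta$ and $\mathbf P_\vartheta(E)\ge1/5$. In this model too, the error is at least $\Delta/2$ with probability at least $1/5$.

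Finally, $\eta J\le648T/(\delta m)$, and hence
$$
\frac\Delta2\ge\frac{\delta\sqrt\eta}{32}\,e^{-\eta J}\ge0.4\sqrt{\frac{\delta d}m}\,\exp\Bigl(-\frac{648\,T}{\delta m}\Bigr). \qquad\square
$$

Let us combine the two bounds. Fix $\delta$, and let $\mathcal M$ be the class of Gaussian models with $\mathbf P(\Omega)\ge9/10$ for $\Sigma=I$. Define the minimax error
$$
R=\inf\Bigl\{r:\ \inf_{\tilde\psi}\sup_{\mathcal M}\mathbf P\{|\tilde\psi-\vartheta_1|\ge r\}<\tfrac15\Bigr\}.
$$

**Corollary 1.** *Let $T=Lm$, $L\ge2$ and $m\ge216d/\delta$. There are positive constants $C_1$ and $c_1$, with $c_1$ depending only on $\delta$ and $C_1$ absolute, such that*
$$
R\le\frac{C_1}{\sqrt T}\bigl(1+\sqrt d\;3^{-L/2}\bigr),
$$
*and, if $T\le d^2/1200$,*
$$
R\ge\frac{c_1}{\sqrt T}\bigl(1+\sqrt d\,e^{-648L/\delta}\bigr).
$$

*Proof.* Take $\ell=\lfloor L/2\rfloor-1$ in Theorem 1, so that $\rho^{2\ell+2}\le3^{1-L}$. Lemma 2 bounds $\sum_t\bar w_t\varepsilon_t$ on $\Omega$, and Chebyshev's inequality gives the upper bound.

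The second term of the lower bound follows from Theorem 3, because $m\le T$. For the first term, let $x_t$ run cyclically through $\sqrt d\,e_1,\dots,\sqrt d\,e_d$, so that $\Omega$ holds. With $\sigma=1$, the laws for $\vartheta=0$ and $\vartheta=T^{-1/2}e_1$ are at total variation distance less than $1/2$. Hence $R\ge T^{-1/2}/2$. $\square$

Now take $m=Ad$ with a fixed integer $A\ge216/\delta$. Up to the constant, this is the shortest length for which (2.1) is possible. Then $L=T/(Ad)$, and there are three regimes.

1. If $d\le T/(A\log T)$, then $R=O(T^{-1/2})$.
2. If $d\log T/T\to\infty$, then $R\ge T^{-o(1)}$, so no polynomial rate is attainable.
3. If $d/T$ stays bounded away from zero, then so does $R$, and no consistent estimator exists.

For regressors independent of the errors, least squares has the rate $T^{-1/2}$ on $\Omega$ in all three regimes. The loss is therefore caused by feedback alone. In particular, the consistency result of [18] for $d\asymp T$ cannot be extended to unrestricted feedback.

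The constants in the two exponents of Corollary 1 do not match. Also, the feedback in Theorem 3 is nonlinear and unknown to the statistician. We do not claim that the logarithm is necessary in narrower classes, such as vector autoregressions.

## 4. Examples

**Example 1.** Let $(\eta_t)_{t\in\mathbb Z}$ be independent standard Gaussian vectors, and let $x_t=\Phi(\eta_{t-1},\eta_{t-2},\dots)$ have a non-singular second moment matrix $\Sigma$. Suppose that the system has bounded gain: for any two input sequences,
$$
\sum_t|\Sigma^{-1/2}(x_t-\tilde x_t)|^2\le M^2\sum_t|\eta_t-\tilde\eta_t|^2, \tag{4.1}
$$
where $M$ does not depend on $T$. We show that $\mathcal C2$ holds as soon as $d\log(ed)=o(T)$.

For a unit vector $u$, the variable
$$
F=\Bigl(\sum_{t\in I_b}(u^*\Sigma^{-1/2}x_t)^2\Bigr)^{1/2}
$$
is an $M$-Lipschitz function of the inputs, and $\mathbf EF^2=m$. The Gaussian Poincaré and concentration inequalities [15] give $|\mathbf EF-\sqrt m|\le M$ and
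$$
\mathbf P\{|F-\sqrt m|>M+s\}\le2e^{-s^2/(2M^2)} .
$$
Suppose that $\delta\sqrt m\ge10M$, and take $s=\delta\sqrt m/10$. Outside the exceptional event we then have $|F^2-m|\le\delta m/2$. A $1/4$-net of the sphere has at most $9^d$ points and determines the norm of a symmetric matrix up to a factor $2$. Hence
$$
\mathbf P(\Omega^c)\le2L\,9^d\exp\Bigl(-\frac{\delta^2m}{200M^2}\Bigr).
$$
Put $\omega=T/(d\log(ed))\to\infty$, and choose
$$
L=\lceil\sqrt\omega\,\log(ed)\rceil,\qquad\delta=\omega^{-1/8}.
$$
Then $\delta^2m\sim d\,\omega^{1/4}$, so $\mathbf P(\Omega^c)\to0$ and $\mathcal C2$ holds. This choice of $L$ depends only on $T$ and $d$.

For instance, consider the stationary solution of
$$
x_t=H(x_{t-1},\varepsilon_{t-1})+\zeta_t,\qquad |H(x,e)-H(x',e')|\le\beta|x-x'|+\beta'|e-e'|,
$$
where $\beta<1$, and $\varepsilon_t$ and $\zeta_t$ are independent standard Gaussian sequences. With $\eta_t=(\varepsilon_t,\zeta_{t+1})$, we have $\Sigma\succeq I$, and (4.1) holds with $M=(1+\beta')/(1-\beta)$. Theorem 2 applies without any knowledge of $H$.

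**Example 2.** Let $z_t\in\mathbb R^k$ be a stable stationary Gaussian autoregression of fixed order $p$. Suppose that the eigenvalues of its spectral density, multiplied by $2\pi$, lie in a fixed interval $[\lambda_-,\lambda_+]\subset(0,\infty)$. Let $y_t$ be a coordinate of $z_t$, and let $x_t=(z_{t-1}^*,\dots,z_{t-p}^*)^*$, so that $d=kp$.

Then $\Sigma\succeq\lambda_-I$, and Parseval's identity gives (4.1) with $M^2=p\lambda_+/\lambda_-$. Therefore, if
$$
k\log k=o(T),
$$
the estimator (3.1) of any linear combination of the coefficients of one equation is asymptotically normal, with the same variance formula as in fixed dimension. The test based on $Z_T$ is ADF. No sparsity of the coefficient matrices is needed.
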